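\documentclass[aps,floatfix]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HS}{{\rm HS}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{Anderson localization in quantum chaos: a proof of the transition for singular kicks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
One parameter scaling predicts that a rotor kicked by the potential $\epsilon|q|^\alpha$ is localized in momentum space for $\alpha>0$ and delocalized for $\alpha<0$, with a critical point at the logarithmic potential, $\alpha=0$. We prove that the transition exists and lies exactly there, for every kick strength, when the free levels carry static noise of arbitrarily small width. The Floquet spectrum is pure point for $\alpha>0$. It contains no eigenvalue for $\alpha\le0$, the critical point included. We also find the exact decay exponent of the localized momentum distribution and lower bounds on the spreading in the other two regimes. For random phases in any dimension we show that there are no eigenvalues whenever the kick amplitudes fail to be $p$-summable for some $p>1$. The method also gives an Anderson model with hopping $O(|x-y|^{-d})$ that has no localized state at any disorder strength, as recently conjectured by Jiang and Shi.
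\end{abstract}

\maketitle

Classical chaos usually comes with extended eigenstates and random matrix spectra \cite{bgs}. The kicked rotor is the best known exception. Its classical momentum diffuses, but quantum interference stops the diffusion, as it does in a disordered wire \cite{fgp}.

Garc\'{\i}a-Garc\'{\i}a and Wang \cite{ggw} used the one parameter scaling theory \cite{aalr} to predict when this happens. If the classical momentum grows as $p^2\sim t^\beta$ in $d$ dimensions, the conductance of a momentum box of side $L$ scales as $L^\gamma$ with $\gamma=d-2/\beta$. The sign of $\gamma$ should then separate insulators from metals. Their one dimensional example \cite{ggw05} is a rotor kicked by
\begin{equation}\label{pot}
V(q)=\epsilon|q|^\alpha\quad(\alpha\ne0),\qquad V(q)=\epsilon\log|q|\quad(\alpha=0),\qquad q\in[-\pi,\pi),
\end{equation}
for which $\gamma=-\alpha/(1-\alpha)$. They supported a transition at $\alpha=0$ by a one loop calculation and by numerics. Chen and Liao \cite{cl} have since derived a sigma model for this rotor and analyzed it to two loops.

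These arguments are not proofs, and they leave room for doubt. Resonance counting \cite{anderson,levitov} and power-law random band matrices \cite{prbm} suggest that non-summable hopping delocalizes. But the hopping of a rotor is translation invariant, and such hopping can leave the states localized even when it is not summable \cite{deng}. Can interference cancel the long jumps of the rotor? Does localization for $\alpha>0$ survive strong kicks? On which side does $\alpha=0$ fall?

We know of no rigorous answer to these questions. The closest results are the following.

\begin{enumerate}
\item {\it Rotors.} Localization is proved for weak analytic kicks \cite{bourgain}, for the nearest neighbor version of the model of Ref.~\cite{fgp} at all couplings \cite{sw26}, and perturbatively for quasi-periodic operators with power-law hopping \cite{sw23}.

\item {\it Localization with hopping $|x-y|^{-a}$.} At strong disorder it holds for $a>d$ \cite{am,js2}. In $d=1$ at arbitrary disorder it was known for $a>8$ \cite{jm}, and Jiang and Shi reached $a>3/2$ for uniformly distributed potentials \cite{js1}. They conjecture \cite{js2} that at $a=d$ some model with a bounded disorder density fails to have pure point spectrum, however weak the hopping.

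\item {\it Delocalization.} Aizenman and Warzel made resonance counting rigorous on trees and gave a general criterion in terms of tunneling amplitudes \cite{aw1,aw2}. Becker and Oltman bound these amplitudes on hyperbolic lattices by Jensen's formula \cite{bo}. In both geometries the volume grows exponentially. On $\Z^d$, $d\ge3$, absolutely continuous spectrum has been announced at weak disorder \cite{oai}. Band matrices with independent power-law hopping are studied in Ref.~\cite{fyy}.
\end{enumerate}

In this paper we answer the three questions for the rotor with one modification: its free phases receive independent, time independent random shifts, for instance Gaussian with any positive variance. Uniform shifts give the usual random phase rotor. The noiseless rotor is not covered.

Section I states and proves one criterion for delocalization and one for localization. Section II applies them to the potentials (\ref{pot}), to a step potential and to the Anderson model. Section III collects the conclusions.

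\section{Localization criteria in quantum chaos}

Let $V$ be a real measurable function on $[-\pi,\pi)^d$ and set $\hbar=1$. In the momentum basis $e_n$, $n\in\Z^d$, the Floquet operator is
\begin{equation}
U=DM,\qquad De_n=\omega_ne_n,\qquad M_{xy}=m_{x-y},\qquad m_n=\int e^{-iV(q)-in\cdot q}\frac{d^dq}{(2\pi)^d},
\end{equation}
where the $\omega_n$ are random points of the unit circle. The momentum distribution at time $t\ge2$ is
\begin{equation}
P(n,t)=(1-r^2)\sum_{k\ge0}r^{2k}\,\E|(U^k)_{n0}|^2,\qquad r=1-1/t .
\end{equation}
It satisfies $\sum_nP(n,t)=1$. We write $\jb n=1+|n|$, and $1_\Lambda$ for the projector on a set of sites. The letters $c,C$ denote positive constants.

For delocalization we need three properties of the phases.
\begin{itemize}
\item[(H1)] Given all other phases, $\omega_n$ has a density between $\rho_->0$ and $\rho_+<\infty$ with respect to normalized arc length.
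\item[(H2)] The law of the phases is invariant under a common rotation $\omega_n\to\zeta\omega_n$, $|\zeta|=1$.
\item[(H3)] The law is invariant and ergodic under each nonzero lattice translation.
\end{itemize}
Independent uniform phases satisfy them. So does the noisy rotor, as we check in Section II.

For $n\neq0$ put $Y_n=1$ if $d>1$, and
\begin{equation}
Y_n=\min\Big\{1,\frac{{\cal T}_{|n|}\log t}{|n|}\Big\},\qquad {\cal T}_L=\big\|[M,1_{[1,L]}]\big\|_1,\qquad\text{if }d=1,
\end{equation}
where $\|\cdot\|_1$ is the trace norm. For $0<\kappa\le1$ define
\begin{equation}\label{Kdef}
K_\kappa(t)^{1+\kappa}=\sup_{|\Lambda|\le t}\ \sum_{n\in\Lambda}|m_n|^{1+\kappa}Y_n^{-\kappa},
\end{equation}
where $\Lambda$ contains only sites $n\ne0$ with $m_n\ne0$. For small $\kappa$ this is a slightly damped version of Anderson's resonance count $\sum_n|m_n|$.

\begin{theorem}\label{deloc}
Assume (H1)--(H3), and that $K_\kappa(t)\to\infty$ for some $\kappa$. Then $U$ almost surely has no eigenvalues. Moreover, there is $c>0$ such that for large $t$
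\begin{equation}\label{spread}
\sum_{n\notin\Lambda}P(n,t)\ge c\qquad\text{for every set $\Lambda$ with }|\Lambda|\le cK_\kappa(t).
\end{equation}
In particular this holds, in any dimension, if $\sum_n|m_n|^p=\infty$ for some $p>1$.
\end{theorem}

We call $(\xi_n)$ {\it analytic noise} if the $\xi_n$ are independent and have, modulo $2\pi$, a common strictly positive real analytic density. Gaussian and Lorentzian laws of any width qualify, as does the uniform law.

\begin{theorem}\label{loc}
Let $d=1$, and let the Fourier coefficients of $V$ obey $|\hat V_n|\le C\jb n^{-1-\alpha}$ with $\alpha>0$. Let $\omega_n=e^{-i(\vartheta_n+\xi_n)}$, with arbitrary real numbers $\vartheta_n$ and analytic noise $\xi_n$. For $1/(1+\alpha)<s<1$,
\begin{equation}\label{fm}
\E\big|[(1-zU)^{-1}]_{xy}\big|^s\le C\jb{x-y}^{-s(1+\alpha)}
\end{equation}
uniformly in $|z|<1$ and in $(\vartheta_n)$. Consequently $P(n,t)\le C\jb n^{-s(1+\alpha)}$ for all $t$, and $U$ almost surely has pure point spectrum.
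\end{theorem}

Neither theorem has a small parameter. To compare with the scaling theory, suppose $|m_n|^2\asymp|n|^{-d-\mu}$ with $0<\mu<2$. Without interference the momentum would perform a L\'evy flight with $\beta=2/\mu$. The last condition of Theorem \ref{deloc} then reads $\mu<d$, which is $\gamma>0$. The factor $Y_n$ is what allows us to reach $\gamma=0$ in one dimension.

\subsection{Response of one and two sites}

For $|z|<1$ let $G=(1-zU)^{-1}$. Unitarity gives
\begin{equation}\label{ward}
G+G^*-1=(1-|z|^2)G^*G=(1-|z|^2)GG^* .
\end{equation}
Hence $g_y=G_{yy}$ has real part at least $1/2$. Define
\begin{equation}
\psi_y=Ge_y/g_y,\qquad X_y=\|\psi_y\|^2\ge1,\qquad f_n=\frac{G_{n0}}{z\,g_ng_0}\quad(n\ne0).
\end{equation}
Here $X_y$ measures how many sites respond to a source at $y$, and $f_n$ is the kick amplitude dressed by interference. The function $f_n$ is analytic in the unit disc, with $|f_n(0)|=|m_n|$.

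To eliminate the sites outside a set $\Lambda$, define for $v\in\ell^2(\Lambda)$
\begin{equation}\label{Sdef}
\phi_v=(1-z1_{\Lambda^c}U)^{-1}v,\qquad S^\Lambda v=z1_\Lambda M\phi_v .
\end{equation}
Neither object depends on the phases in $\Lambda$. From the orthogonal sum $\phi_v=v+z1_{\Lambda^c}U\phi_v$ we get
\begin{equation}\label{flux}
(1-zU)\phi_v=(1-DS^\Lambda)v,\qquad \|v\|^2-\|S^\Lambda v\|^2=(1-|z|^2)\|\phi_v\|^2 .
\end{equation}
Thus $\|S^\Lambda\|\le|z|$ and $1_\Lambda G1_\Lambda=(1-DS^\Lambda)^{-1}$.

{\it One site.} Taking $\Lambda=\{y\}$ shows that $\psi_y=\phi_{e_y}$ does not depend on $\omega_y$. With $b_y=\omega_yS^{\{y\}}$,
\begin{equation}\label{one}
g_y=\frac1{1-b_y},\qquad X_y=\frac{1-|b_y|^2}{1-|z|^2},\qquad W_y:=(1-|z|^2)\|Ge_y\|^2=\frac{1-|b_y|^2}{|1-b_y|^2}.
\end{equation}
The last expression is a Poisson kernel in $\omega_y$. By (H1),
\begin{equation}\label{poisson}
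\rho_-\le\E[W_y\mid\omega_x,\ x\ne y]\le\rho_+ .
\end{equation}
Put $p_n=|\psi_0(n)|^2/X_0$ at $z=r$. Parseval's identity and (H2) give $P(n,t)=\E[W_0p_n]$, so
\begin{equation}\label{Pp}
\rho_-\E p_n\le P(n,t)\le\rho_+\E p_n .
\end{equation}
Since $\psi_0(n)=z\omega_n(M\psi_0)(n)$ for $n\ne0$, we also have
\begin{equation}\label{trivial}
|f_n|\le2\sqrt{X_0}.
\end{equation}

{\it Two sites.} For $\Lambda=\{0,n\}$ write $S=S^\Lambda$, $\phi_0=\phi_{e_0}$, $\phi_n=\phi_{e_n}$, $u=\psi_0(n)$ and $u'=\psi_n(0)$. Equation (\ref{flux}) gives
\begin{equation}\label{two}
\psi_0=\phi_0+u\phi_n,\qquad \psi_n=\phi_n+u'\phi_0,\qquad u=\frac{\omega_nS_{n0}}{1-\omega_nS_{nn}},\qquad u'=\frac{\omega_0S_{0n}}{1-\omega_0S_{00}} .
\end{equation}
It also gives $1/g_n=1-\omega_n(S_{nn}+u'S_{n0})$, and therefore
\begin{equation}\label{ftwo}
zf_n=u/g_n=\omega_nS_{n0}(1-uu').
\end{equation}

\subsection{Stability of the kick amplitudes}

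In this subsection and the next we assume (H1)--(H3). We show first that, in a localized system, interference cannot make $f_n$ much smaller than $m_n$. The starting point is the subharmonicity of $\log|f_n|$, an idea due to Herman \cite{herman} and applied to tunneling in Ref.~\cite{bo}. Alone it loses a power of $n$, which is too much at the critical point. We avoid the loss with a trace norm estimate and a stopping argument of the kind used in Hardy space theory \cite{burk}.

\begin{lemma}\label{harnack}
If $z,z'$ are at hyperbolic distance $\ell$, then $X_y(z')\le16e^{2\ell}X_y(z)$. If $z'$ lies on the segment $[0,z]$, then $X_y(z')\le16X_y(z)$.
\end{lemma}

\begin{proof}
Let $h(z)=(1+|z|)/(1-|z|)$, the exponential of the hyperbolic distance from $0$ to $z$. Then $1/h(z)\le1-|z|^2\le4/h(z)$. The Schwarz--Pick lemma gives $h(b_y(z))\le e^\ell h(b_y(z'))$. By (\ref{one}), $X_y(z')\le16e^\ell X_y(z)h(z')/h(z)$. The ratio $h(z')/h(z)$ is at most $e^\ell$, and it equals $e^{-\ell}$ on the segment.
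\end{proof}

\begin{lemma}\label{trace}
Let $d=1$ and $Z_n=|f_n|/\sqrt{X_0X_n}$. For every $|z|<1$, $\E Z_n(z)\le{\cal T}_{|n|}/(\rho_-|n|)$.
\end{lemma}

\begin{proof}
By continuity we may take $z\ne0$. For a fixed unit vector $v$ let
\[
A_v(y)=\frac{|\langle v,Ge_y\rangle|}{\|Ge_y\|},\qquad A'_v(x)=\frac{|\langle e_x,GDv\rangle|}{\|Ge_x\|}.
\]
The quantity $A_v(y)$ depends only on $\psi_y$, hence not on $\omega_y$. Also $\E G=1$ by (H2). Therefore (\ref{poisson}) and (\ref{ward}) give
\[
\rho_-\sum_y\E A_v(y)^2\le(1-|z|^2)\E\|G^*v\|^2=1 .
\]
The same bound holds for $A'_v$. Indeed $GD=D(1-zMD)^{-1}$, and corresponding rows and columns of $G$ have equal norms. So $A'_v$ is the function $A_{\bar v}$ of the operator $DM^T$.

Let $I=[1,|n|]$ and take the singular value decomposition $[M,1_I]=\sum_j\sigma_j|v'_j\rangle\langle v_j|$. We have $[G,1_I]=zGD[M,1_I]G$. If $y\in I$ then $y+n\notin I$, so
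\[
\frac{|G_{y+n,y}|}{|z|\,\|Ge_{y+n}\|\,\|Ge_y\|}\le\sum_j\sigma_jA'_{v_j'}(y+n)A_{v_j}(y).
\]
The left side has the law of $Z_n$. Sum over $y\in I$, take expectations and apply Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{lower}
For each $0<\kappa\le1$ there are $0<\delta<1$ and $c>0$ with the following property. If $\Pp(X_0(r)>K)\le\delta$, then for every $n\ne0$ with $m_n\ne0$,
\begin{equation}
\E\big[|f_n(r)|;\ X_0(r),X_n(r)\le2000K\big]\ge c\,|m_n|^{1+\kappa}(KY_n)^{-\kappa}.
\end{equation}
\end{lemma}

\begin{proof}
The hypothesis forces $K\ge1$. Run a planar Brownian motion from $0$, independent of the phases. Let $z_*$ be its position when for the first time either $|z|=r$ or $\max(X_0,X_n)=2000K$. Let $\cal S$ be the event $|z_*|<r$. Probabilities now refer to both the path and the phases.

We use a property of the Poisson kernel. A path started at $z$ first meets a circle $|z'|=r'$, with $|z|<r'\le1$, within an angle $1-|z|$ of $\arg z$ with probability at least an absolute constant $c_0$.

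{\it Early stopping is rare.} On $\cal S$, continue the path until it meets the circle of radius $r$, at $r\zeta$. With conditional probability at least $c_0$, the points $z_*$ and $|z_*|\zeta$ are at hyperbolic distance at most $1$. Both parts of Lemma \ref{harnack} then give $\max(X_0,X_n)(r\zeta)\ge2000K/(256e^2)>K$. The point $\zeta$ is uniform and independent of the phases. By (H2) and (H3), $c_0\Pp({\cal S})\le2\delta$. We choose $\delta=c_0\kappa/4$, so that $p:=\Pp({\cal S})\le\kappa/2$.

{\it The stopped amplitude is not large.} We claim
\begin{equation}\label{stopped}
\E|f_n(z_*)|\le CKY_n .
\end{equation}
The bound $CK$ follows from (\ref{trivial}). For the other bound in $d=1$, let $\cal D$ be the disc of radius $(1-|z_*|)/2$ about $z_*$. On $\cal D$ we have $X_0,X_n\le CK$ by Lemma \ref{harnack}. The mean value inequality gives
\[
|f_n(z_*)|\le CK\int_{\cal D}Z_n(z')\frac{d^2z'}{(1-|z'|)^2}.
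\]
If $z'\in\cal D$, then $1-|z'|\ge1/(2t)$, and the path visits the set $\{z:|z-z'|\le(1-|z|)/2\}$ before leaving the unit disc. From that set, with probability at least $c_0$, it leaves the unit disc within a distance $C(1-|z'|)$ of $z'$. The visit therefore has probability at most $C(1-|z'|)$, and it is independent of the phases. By Lemma \ref{trace},
\[
\E|f_n(z_*)|\le CK\frac{{\cal T}_{|n|}}{|n|}\int_{|z'|\le1-1/(2t)}\frac{d^2z'}{1-|z'|}\le CK\frac{{\cal T}_{|n|}\log t}{|n|}.
\]
This proves (\ref{stopped}).

{\it Subharmonicity.} Let $F=|f_n(z_*)|/|m_n|$. Since $\log|f_n|$ is subharmonic, $\E\log F\ge0$. In particular $\E F\ge1$. Concavity of the logarithm, applied separately on $\cal S$ and on its complement, gives
\[
0\le(1-p)\log\frac{\E[F;{\cal S}^c]}{1-p}+p\log\frac{\E F}{p}\le(1-p)\log\E[F;{\cal S}^c]+p\log\E F+\log2 .
\]
As $p\le\kappa/2\le1/2$, it follows that $\E[F;{\cal S}^c]\ge\frac14(\E F)^{-\kappa}$. On ${\cal S}^c$ we have $z_*=r\zeta$ and $X_0,X_n\le2000K$ at that point. Use (H2) to replace $\zeta$ by $1$, and insert (\ref{stopped}).
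\end{proof}

\subsection{Resonances and absence of eigenvalues}

Two localized states coupled by an amplitude $\tau$ hybridize with probability of order $\tau$. The next lemma is an exact form of this statement. Because $P(n,t)$ is normalized, it can be summed over $n$ with no estimate on the correlations between resonances.

\begin{lemma}\label{res}
For $K\ge1$ and $n\ne0$,
\begin{equation}
\E\big[|f_n(r)|;\ X_0(r),X_n(r)\le K\big]\le CK\big(P(n,t)+P(-n,t)+1/t\big).
\end{equation}
\end{lemma}

\begin{proof}
Set $z=r\ge1/2$ and suppose $X_0,X_n\le K$. If $\max(|u|,|u'|)>1/2$, then (\ref{ftwo}) gives
\[
|rf_n|\le2|u|\le4K\big(|u|^2/X_0+|u'|^2/X_n\big).
\]
The expectation of the right side is $4K(\E p_n+\E p_{-n})$, and (\ref{Pp}) applies.

If $|u|,|u'|\le1/2$, then $|rf_n|\le\frac54\tau$ with $\tau=|S_{n0}|\le1$. Also $\|\phi_0\|,\|\phi_n\|\le2\sqrt K$ by (\ref{two}). Configurations with $\tau<16K/t$ contribute at most $CK/t$. It remains to bound $\E[\tau;{\cal A}]$, where
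\[
{\cal A}=\{\|\phi_0\|,\|\phi_n\|\le2\sqrt K,\ \tau\ge16K/t\}.
\]
Neither $\tau$ nor $\cal A$ depends on $\omega_n$. On $\cal A$, (\ref{flux}) gives $\|1-SS^*\|=\|1-S^*S\|\le16K/t\le\tau$. Hence $1-|S_{nn}|\le1-|S_{nn}|^2\le\tau^2+\tau\le2\tau$.

Consider the arc of values of $\omega_n$ with $\arg\omega_n+\arg S_{nn}\in[\tau,2\tau]$, where $\arg0=0$. Its conditional probability is at least $\rho_-\tau/2\pi$. On it $\tau/2\le|1-\omega_nS_{nn}|\le4\tau$, so $1/4\le|u|\le2$. Then $X_0\le36K$ by (\ref{two}), and $p_n\ge1/(576K)$. Thus $\E[\tau;{\cal A}]\le CK\,\E p_n$.
\end{proof}

Lemmas \ref{lower} and \ref{res} combine into our main inequality. If $\Pp(X_0(r)>K)\le\delta$, then
\begin{equation}\label{master}
|m_n|^{1+\kappa}Y_n^{-\kappa}\le CK^{1+\kappa}\big(P(n,t)+P(-n,t)+1/t\big).
\end{equation}
We also need a unitary version of the zero-one law of Ref.~\cite{aw2}.

\begin{lemma}\label{zeroone}
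Let ${\cal B}_y=\{\sup_{0\le r<1}X_y(r)<\infty\}$. If $m_n\ne0$ for some $n\ne0$, then $\Pp({\cal B}_0)$ is $0$ or $1$.
\end{lemma}

\begin{proof}
The entries of $S=S^{\{0,n\}}$ are bounded analytic functions, and $S_{n0}=m_nz+O(z^2)$. So they have radial limits almost everywhere, and the limit of $S_{n0}$ is almost everywhere nonzero. By (H2) this holds almost surely at $z=1$.

Fix all phases except $\omega_n$, and suppose ${\cal B}_0$ has positive conditional probability. By (H1) it contains two values of $\omega_n$ with $\omega_nS_{nn}(1)\ne1$. These give two distinct finite limits of $u$ in (\ref{two}). Hence $\phi_0$ and $\phi_n$ both stay bounded as $r\to1$. So does $\psi_n$, unless $\omega_0S_{00}(1)=1$, which has probability zero.

Thus ${\cal B}_0\subset{\cal B}_n$ up to a null set. The two events have equal probability, so ${\cal B}_0$ is invariant under translation by $n$. Now use (H3).
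\end{proof}

\begin{proof}[Proof of Theorem \ref{deloc}]
Sum (\ref{master}) over at most $t$ sites. This shows that $\Pp(X_0(r)>K)\le\delta$ implies $K_\kappa(t)\le CK$. Hence, for a constant $c_1>0$,
\begin{equation}\label{large}
\Pp\big(X_0(r)>c_1K_\kappa(t)\big)>\delta .
\end{equation}
Letting $t\to\infty$ gives $\Pp({\cal B}_0)<1$. By Lemma \ref{zeroone}, $\Pp({\cal B}_0)=0$.

We now follow Simon and Wolff \cite{simonwolff}. By (H2) and Fubini's theorem, the set ${\cal N}=\{\zeta:\sup_rX_0(r\bar\zeta)<\infty\}$ almost surely has zero length. It does not depend on $\omega_0$. Let $\mu_0$ be the spectral measure of $e_0$. Every atom $\zeta$ of $\mu_0$ lies in $\cal N$, because at $z=r\bar\zeta$ we have $\|Ge_0\|\le1/(1-r)$ and ${\rm Re}\,g_0\ge\mu_0(\{\zeta\})/(1-r)$.

By (\ref{one}) the uniform average of $g_0$ over $\omega_0$ is $1$ for all $z$. So the uniform average of $\mu_0$ is normalized arc length. With (H1) this gives $\mu_0({\cal N})=0$ almost surely. The same holds at every site, so $U$ has no eigenvalues.

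Finally, by (\ref{two}) the uniform average of $|\psi_0(n)|^2$ over $\omega_n$ is $|S_{n0}|^2/(1-|S_{nn}|^2)\le1$. Hence $\E|\psi_0(n)|^2\le\rho_+$ for all $n$. Restricting to the event in (\ref{large}),
\[
\sum_{n\notin\Lambda}\E p_n\ge\delta-\frac{\rho_+|\Lambda|}{c_1K_\kappa(t)} .
\]
With (\ref{Pp}) this proves (\ref{spread}). For the last assertion take $\kappa=p-1$, noting that $p<2$ and $Y_n\le1$.
\end{proof}

\subsection{Localization at every kick strength}

We now prove Theorem \ref{loc}. Rare stretches of phases act as barriers. They cut the lattice into weakly coupled blocks, to which we apply a fractional moment expansion \cite{am,joye,dmr}. Barriers go back to Ref.~\cite{ss}, and Ref.~\cite{js1} combines them with fractional moments for power-law hopping. Two ingredients take us to all $\alpha>0$ and all kicks: a barrier that exists for every $V$, and a block average that is uniform in the block size. The latter uses Hilbert--Schmidt norms, as in Ref.~\cite{aenss}.

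{\it Step 1: reduction to Lorentzian noise.} Let $\hat\rho_k$ be the Fourier coefficients of the noise density $\rho$. They decay exponentially. For $a<1$ close to $1$, the function $\sum_k\hat\rho_ka^{-|k|}e^{ik\xi}$ is uniformly close to $\rho$, so it is a probability density. Its convolution with the Poisson kernel of radius $a$ is $\rho$. Each $\xi_n$ is thus a sum of two independent variables. We condition on the first and absorb it, together with $\arg z$, into $\vartheta_n$. We may then assume $z=r\in[0,1)$ and
\begin{equation}\label{mobius}
\omega_n=\frac{a_n+\eta_n}{1+\bar a_n\eta_n},\qquad|a_n|=a,
\end{equation}
with $\eta_n$ independent and uniform on the circle. Fix $s<s'<1$ and put $\theta=s/s'$.

\begin{lemma}\label{block}
Let $I$ be a finite set with phases (\ref{mobius}). Let $v$ be a fixed vector and $A,\Sigma$ fixed matrices acting on $\ell^2(I)$, with $\|\Sigma\|<1$. For every event $\cal E$ of positive probability,
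\[
\E\big[\|A(1-D\Sigma)^{-1}Dv\|^s\,\big|\,{\cal E}\big]\le C\,\Pp({\cal E})^{-\theta}\|A\|_\HS^s\|v\|^s,
\]
where $C$ depends only on $a,s,s'$.
\end{lemma}

\begin{proof}
Replacing every $\eta_n$ by $\zeta\eta_n$ with $|\zeta|=1$ preserves the law. The resulting matrix $D(\zeta)=\sum_kD_k\zeta^k$ is analytic and contractive for $|\zeta|\le1$, with $\|D_0\|=a$ and $\|D_k\|\le a^{k-1}$ for $k\ge1$. The function $h(\zeta)=\langle v,(1-D(\zeta)\Sigma)^{-1}v\rangle$ has positive real part. Averaging over the unit circle,
\[
\cos(\pi s'/2)\oint|h|^{s'}\le{\rm Re}\,h(0)^{s'}\le(1-a)^{-s'}\|v\|^{2s'} .
\]
Polarization gives the corresponding bound for matrix elements between two different vectors. Applying it to each $D_kv$ and summing yields
\[
\E|\langle v',(1-D\Sigma)^{-1}Dv\rangle|^{s'}\le C\|v'\|^{s'}\|v\|^{s'} .
\]
Take $v'=A^*v''$ with $v''$ a standard complex Gaussian vector, and average over $v''$. This gives $\E\|A(1-D\Sigma)^{-1}Dv\|^{s'}\le C\|A\|_\HS^{s'}\|v\|^{s'}$. H\"older's inequality finishes the proof.
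\end{proof}

{\it Step 2: a periodic configuration with a gap.} The operator $\tilde D={\rm diag}(e^{2\pi in/k})$ translates $q$ by $2\pi/k$. Hence $(\tilde DM)^k$ is multiplication by $\exp[-i\sum_{j=1}^kV(q+2\pi j/k)]$, and
\[
\sum_{j=1}^kV(q+2\pi j/k)=k\sum_l\hat V_{kl}\,e^{iklq}=k\hat V_0+O(k^{-\alpha})
\]
uniformly in $q$. For large $k$ the spectrum of $\tilde DM$ is therefore not the whole circle. Multiplying by a constant phase, we obtain $D_*={\rm diag}(\omega^*_n)$ and $0<\Delta\le1/2$ such that ${\rm Re}\,(D_*M)\le1-2\Delta$ as a quadratic form.

Let $B$ be any set of sites on which $|\omega_n-\omega_n^*|\le\Delta$. Then $1-r1_BU1_B$ has real part at least $\Delta$, so its inverse has norm at most $1/\Delta$. We use Jaffard's theorem in its quantitative form \cite{jaffard}. It states that the matrices with $|A_{xy}|\le C\jb{x-y}^{-1-\alpha}$ form a Banach algebra, and that if such an $A$ is invertible on $\ell^2(\Z)$, then $A^{-1}$ obeys the same bound with a constant depending only on $C$, $\alpha$ and a bound on $\|A^{-1}\|$.

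In particular $M=e^{-iV}$ belongs to this algebra. With $\Lambda=B^c$, (\ref{Sdef}) reads
\[
S:=S^\Lambda=r1_\Lambda M\big[1+(1-r1_BU1_B)^{-1}r1_BU\big]1_\Lambda .
\]
Therefore
\begin{equation}\label{Sdecay}
|S_{xy}|\le C\jb{x-y}^{-1-\alpha},
\end{equation}
with $C$ independent of $B$, $r$ and the phases.

{\it Step 3: blocks.} Fix the sites $x,y$ of (\ref{fm}) and integers $\ell\ge1$, $N\ge3$. Put $R=2N\ell$. Divide each window $[jR,jR+R/2)$, $j\in\Z$, into $N$ cells of length $\ell$. A cell is a {\it barrier} if it contains neither $x$ nor $y$, and $|\omega_n-\omega^*_n|\le\Delta$ throughout it. Every cell not containing $x$ or $y$ is a barrier with probability at least some $p_*(\ell)>0$, independent of the arguments of the $a_n$.

Let $B_j$ be the first barrier in window $j$. If there is none, let $B_j$ be an empty cut at the right end of the window and set $\iota_j=1$. Otherwise set $\iota_j=0$. Let $B=\bigcup_jB_j$, and let $I_j$ be the block of sites between $B_{j-1}$ and $B_j$. Then
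\[
[jR-R/2,\,jR)\subset I_j\subset[(j-1)R,\,jR+R/2).
\]
Write $S_{[jk]}=1_{I_j}S1_{I_k}$. Adjacent blocks have at most $l$ pairs of sites at distance $l$, and $\sum_{l>\ell}l^{-1-2\alpha}\le C\ell^{-2\alpha}$. Other pairs of blocks are at distance at least $(|j-k|-1)R/2$. So (\ref{Sdecay}) gives
\begin{align}
\|S_{[j,j+1]}\|_\HS+\|S_{[j+1,j]}\|_\HS&\le C(\ell^{-\alpha}+\iota_j),\label{near}\\
\|S_{[jk]}\|_\HS&\le CR^{-\alpha}|j-k|^{-1-\alpha}\qquad(|j-k|\ge2).\label{far}
\end{align}

Let $\cal F$ record the positions of all the $B_j$ and the phases on them. It determines $S$. Given $\cal F$, the blocks are independent. The phases in $I_j$ have the law (\ref{mobius}) conditioned on one event, namely that no cell of window $j$ lying in $I_j$ is a barrier. Call the probability of this event $\pi_j$.

The pairs $(\pi_j,\iota_j)$ are independent. If $Q_k$ is the probability that the first $k$ cells of window $j$ are not barriers, then
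\begin{equation}\label{pi}
\E\pi_j^{-\theta}=\sum_{k=0}^{N-1}(Q_k-Q_{k+1})Q_k^{-\theta}+Q_N^{1-\theta}\le\int_0^1\frac{dQ}{Q^\theta}=\frac1{1-\theta},
\qquad
\E[\iota_j\pi_j^{-\theta}]\le(1-p_*)^{(N-2)(1-\theta)} .
\end{equation}

{\it Step 4: expansion.} Since $x,y\notin B$, we have $G_{xy}=[(1-DS)^{-1}]_{xy}$. For a finite set $\cal J$ of blocks let $G^{\cal J}$ be the same inverse with $S$ compressed to $\cal J$. As $\|S\|\le r<1$, $G^{\cal J}_{xy}\to G_{xy}$ when $\cal J$ exhausts $\Z$. By Fatou's lemma it suffices to bound $\E|G^{\cal J}_{xy}|^s$ uniformly in $\cal J$.

Let $y\in I_i$. For $j\ne i$, the block inversion formula gives
\[
G^{\cal J}_{[ji]}=\sum_{k\in{\cal J}\setminus j}G^{\cal J}_{[jj]}\,D\,S_{[jk]}\,G^{{\cal J}\setminus j}_{[ki]} .
\]
Here $G^{\cal J}_{[jj]}=(1-D\Sigma)^{-1}$ with $\|\Sigma\|\le r$, by the computation leading to (\ref{flux}). Neither $\Sigma$ nor $G^{{\cal J}\setminus j}$ depends on the phases in $I_j$. For any $A$ determined by $\cal F$, Lemma \ref{block} gives
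\[
\E\big[\|AG^{\cal J}_{[ji]}e_y\|^s\,\big|\,{\cal F}\big]\le C\pi_j^{-\theta}\|A\|_\HS^s\sum_{k\in{\cal J}\setminus j}\E\big[\|S_{[jk]}G^{{\cal J}\setminus j}_{[ki]}e_y\|^s\,\big|\,{\cal F}\big].
\]
For $j=i$ the same bound holds with the sum replaced by $1$, because $De_y=\omega_ye_y$.

Start with $A=\langle e_x|$, where $x\in I_j$, and iterate. The result is a sum over self-avoiding paths $j=j_0,\dots,j_L=i$ with weights
\[
\prod_{l=0}^LC\pi_{j_l}^{-\theta}\ \prod_{l=1}^L\|S_{[j_{l-1}j_l]}\|_\HS^s .
\]
Insert (\ref{near}) and (\ref{far}). A self-avoiding path steps between $k$ and $k+1$ at most once, and if it does, it visits $k$. So each $\iota_k$ appears at most once, and always together with $\pi_k^{-\theta}$. By independence and (\ref{pi}), the mean weight is at most
\[
C\prod_{l=1}^L\varepsilon_0\jb{j_l-j_{l-1}}^{-\nu},\qquad\nu=s(1+\alpha)>1,\qquad\varepsilon_0=C\big(\ell^{-\alpha s}+(1-p_*)^{(N-2)(1-\theta)}\big).
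\]
The constants do not depend on $\ell$ or $N$. Choosing first $\ell$ and then $N$ large makes $\varepsilon_0$ as small as we wish. Since $\sum_k\jb{j-k}^{-\nu}\jb{k-i}^{-\nu}\le C\jb{j-i}^{-\nu}$, the sum over paths is at most $C\jb{j-i}^{-\nu}$. Each of the labels $i,j$ has at most two possible values, and $R$ is now fixed. This proves (\ref{fm}).

{\it Step 5: dynamics and spectrum.} We argue as in Ref.~\cite{graf}. Multiplying $U$ by an independent uniform phase changes neither $P$ nor (\ref{fm}), and makes (H1) and (H2) hold. Since $p_n\le\min(1,|\psi_0(n)|^2)\le2^s|G_{n0}|^s$, (\ref{Pp}) gives $P(n,t)\le C\jb n^{-\nu}$.

By Wiener's theorem the limit $P(n,\infty)$ exists, and $\sum_nP(n,\infty)$ is the mean squared norm of the pure point component of $e_0$. By dominated convergence this sum is $1$. The same argument applies to every $e_y$. Theorem \ref{loc} is proved. \qed

\section{The Anderson transition for singular kicks}

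We turn to the one dimensional rotor with period $T>0$, flux $\chi$ and analytic noise $\xi_n$,
\begin{equation}\label{rotor}
U={\rm diag}\big(e^{-iT(n+\chi)^2/2-i\xi_n}\big)\,e^{-iV(q)} .
\end{equation}
We take $T/2\pi$ irrational. The distribution $P(n,t)$ now includes a uniform average over $\chi\in[0,2\pi/T)$. For uniform noise $T$ and $\chi$ drop out.

To check (H1)--(H3), multiply $U$ by an independent uniform phase. This affects neither $P$ nor the spectral type. Then $\omega_n=\exp[-i(Tn^2/2+\theta_1n+\theta_0+\xi_n)]$, with $(\theta_1,\theta_0)$ uniform on the torus, so (H2) holds. The conditional law of $\omega_n$ is a mixture of rotated noise laws, which gives (H1).

Translation by $k\ne0$ acts on the torus as $(\theta_1,\theta_0)\to(\theta_1+kT,\ \theta_0+k\theta_1+k^2T/2)$. This skew shift is ergodic. Indeed, the Fourier coefficients of an invariant function satisfy $|\hat F(j+kl,l)|=|\hat F(j,l)|$, so they vanish for $l\ne0$, and $l=0$ reduces to an irrational rotation. The product with the mixing shift of the noise is also ergodic, which gives (H3).

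\subsection{Transition induced by a power-law singularity}

\begin{theorem}\label{main}
Let $V$ be given by (\ref{pot}), with $\alpha\le1$ and any $\epsilon\ne0$.
\begin{itemize}
\item[(a)] If $\alpha>0$, then for every $\chi$ the spectrum of (\ref{rotor}) is almost surely pure point. For $0<\alpha<1$ the saturated momentum distribution is $P(n,\infty)=|n|^{-1-\alpha+o(1)}$.
\item[(b)] If $\alpha=0$, then for almost every $\chi$ there are almost surely no eigenvalues. For every $\nu<1$,
\[
\liminf_{t\to\infty}\sum_{|n|>(\log t)^\nu}P(n,t)>0 .
\]
\item[(c)] If $\alpha<0$, then for almost every $\chi$ there are almost surely no eigenvalues. With $\gamma=-\alpha/(1-\alpha)$, for every $\nu<\gamma/2$,
\[
\liminf_{t\to\infty}\sum_{|n|>t^\nu}P(n,t)>0 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
The potential is even, so $m_{-n}=m_n$. Let $n>0$.

(a) For $0<\alpha<1$, an integration by parts gives
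\[
m_n=\frac{i\epsilon\alpha}{\pi}\,n^{-1-\alpha}\int_0^{\pi n}y^{\alpha-1}e^{-iV(y/n)}\sin y\,dy .
\]
The derivative of $y^{\alpha-1}e^{-iV(y/n)}$ is $O(y^{\alpha-2})$. So the range $y>y_0$ contributes $O(y_0^{\alpha-1})$, uniformly in $n$, and the integral tends to $\Gamma(\alpha)\sin(\pi\alpha/2)\ne0$. Thus $|m_n|\asymp n^{-1-\alpha}$ for large $n$. The same computation without the exponential gives $\hat V_n=O(n^{-1-\alpha})$. For $\alpha=1$ this last bound is elementary. Theorem \ref{loc} yields the pure point spectrum and the upper bound on $P$.

For the lower bound, (\ref{fm}) gives $\E X_0^{s/2}\le2^s\sum_n\E|G_{n0}|^s\le C$, uniformly in $r$. Hence (\ref{master}) holds with $K$ independent of $t$. Since $U^T=D^{-1}UD$, translation invariance gives $P(n,t)=P(-n,t)$. Letting $t\to\infty$, we find $P(n,\infty)\ge c_\kappa|m_n|^{1+\kappa}$ for every $0<\kappa\le1$.

(b) An integration by parts now gives
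\begin{equation}\label{logcoef}
m_n=\frac{i\epsilon}{\pi}\,n^{-1+i\epsilon}\int_0^{\pi n}y^{-1-i\epsilon}\sin y\,dy=c_\epsilon n^{-1+i\epsilon}+O(n^{-2}),
\end{equation}
with $c_\epsilon=(\epsilon/\pi)\Gamma(-i\epsilon)\sinh(\pi\epsilon/2)\ne0$.

Next we show ${\cal T}_L\le C\log(L+1)$. Up to signs and transposition, $[M,1_{[1,L]}]$ consists of four blocks with entries $m_{j+k}$, where $j,k\in\{\frac12,\frac32,\dots\}$ and $j<L$. The error term in (\ref{logcoef}) has trace norm at most the sum of the norms of its rows, which is $C\sum_jj^{-3/2}<\infty$. For the main term write
\[
(j+k)^{-1+i\epsilon}=\frac1{\Gamma(1-i\epsilon)}\int_0^\infty\lambda^{-i\epsilon}e^{-\lambda j}e^{-\lambda k}\,d\lambda .
\]
This is an integral of rank one matrices, and $\sum_ke^{-2\lambda k}=1/(2\sinh\lambda)$. Its trace norm is therefore at most
\[
C\int_0^\infty\min\Big(L,\frac1{\sinh\lambda}\Big)^{1/2}\frac{d\lambda}{\sqrt{\sinh\lambda}}\le C\log(L+1).
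\]
It follows that $Y_n\le C(\log t)^2/n$ for $n\le t$. By (\ref{Kdef}) and (\ref{logcoef}), $K_\kappa(t)^{1+\kappa}\ge c(\log t)^{1-2\kappa}$ for large $t$. Apply Theorem \ref{deloc} with $\kappa$ small.

(c) The substitution $q=n^{\gamma-1}y$ gives
\[
m_n=\frac{n^{\gamma-1}}{2\pi}\int_{|y|<\pi n^{1-\gamma}}e^{-in^\gamma\Phi(y)}dy,\qquad\Phi(y)=\epsilon|y|^\alpha+y .
\]
The function $\Phi'$ is monotone on each half line and has exactly one zero, which is simple. By stationary phase, a smoothly cut off neighborhood of that zero contributes to the integral a term of modulus $(c+o(1))n^{-\gamma/2}$. Elsewhere $|\Phi'|\ge c$, and van der Corput's lemma bounds the rest by $O(n^{-\gamma})$. Thus $|m_n|\asymp n^{-1+\gamma/2}$ for large $n$, and $K_\kappa(t)\ge c\,t^{\gamma/2-\kappa/(1+\kappa)}$. Apply Theorem \ref{deloc} with $\kappa$ small.
\end{proof}

The transition is therefore at $\alpha=0$ whatever the kick strength and the noise width, and the critical point itself is delocalized. In the insulator the mean momentum distribution follows the amplitude $|m_n|$ and not its square. This is the contribution of the rare resonances counted in Lemma \ref{res}.

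\subsection{Delocalization induced by a step, and the Anderson model}

Let $V(q)=\epsilon\,{\rm sgn}\,q$ with $\sin\epsilon\ne0$. Then
\begin{equation}\label{step}
m_n=-\sin\epsilon\,\frac{1-(-1)^n}{\pi n},\qquad n\ne0 .
\end{equation}
Each of the two terms has the Hankel structure used in part (b), since the factor $(-1)^n$ is a diagonal conjugation. So ${\cal T}_L\le C\log(L+1)$, and all conclusions of Theorem \ref{main}(b) hold.

In this example the classical force vanishes almost everywhere and the classical momentum does not spread. It is the quantum amplitudes that decide the phase. This agrees with the critical statistics found numerically for step potentials \cite{ggw06}.

The Cayley transform of Ref.~\cite{fgp} carries these results over to disordered Hamiltonians.

\begin{theorem}\label{lloyd}
Let $H=\lambda J+{\rm diag}(v_n)$, with $J$ bounded and self-adjoint and $v_n$ independent standard Cauchy variables. For every $\lambda\ne0$ the following hold almost surely.
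\begin{itemize}
\item[(a)] On $\Z$, if $J$ is translation invariant and $|J_{xy}|\le C\jb{x-y}^{-a}$ with $a>1$, then $H$ has pure point spectrum.
\item[(b)] On $\Z$, if $J$ is multiplication by ${\rm sgn}\,q$, so that $|J_{xy}|\le C\jb{x-y}^{-1}$, then $H$ has no eigenvalues.
\item[(c)] On $\Z^d$, for any $d$ and a suitable $J$ independent of $\lambda$ with $|J_{xy}|\le C\jb{x-y}^{-d}$, $H$ has no eigenvalues.
\end{itemize}
\end{theorem}

\begin{proof}
We use two facts from Ref.~\cite{simonwolff} about the spectral measure $\mu$ of $e_0$ as $v_0$ varies. First, its integral over $v_0$ is Lebesgue measure. Second, if $\int(E'-E)^{-2}d\mu(E')<\infty$ for almost every $E$ at one value of $v_0$, then $\mu$ is pure point for almost every $v_0$.

For real $E$ put
\[
A=\lambda J-E,\qquad M=\frac{A-i}{A+i},\qquad\omega_n=\frac{v_n-i}{v_n+i}.
\]
The $\omega_n$ are independent and uniform. For $\varphi\in\ell^2$ and $\psi=(A+i)\varphi$, direct substitution shows that at each site
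\begin{equation}\label{cayley}
((H-E)\varphi)(n)=0\quad\Longleftrightarrow\quad\psi(n)=(U\psi)(n).
\end{equation}

(a) Here $M=e^{-iV}$ with $V=2\,{\rm arccot}\,A$, and ${\rm arccot}$ is analytic near the real axis. By Jaffard's theorem and the holomorphic functional calculus, $|\hat V_n|\le C\jb n^{-a}$. Theorem \ref{loc} gives $\sup_r\E X_0(r)^{s/2}<\infty$. By Fatou's lemma, almost surely $\psi_0(r)$ has a weak limit point $\psi\in\ell^2$ as $r\to1$. It satisfies $\psi(0)=1$, and $\psi=U\psi$ away from $0$.

By (\ref{cayley}), there is $\varphi\ne0$ such that $(H-E)\varphi$ is a multiple of $e_0$. By Fubini's theorem this holds almost surely for almost every $E$. The multiple is nonzero unless $E$ is one of the countably many eigenvalues. Hence $\int(E'-E)^{-2}d\mu(E')<\infty$ for almost every $E$, and the second fact applies. The same holds at every site.

(b) For each $E$, the operator $M$ is a step kick (\ref{step}) times a constant phase. The proof of Theorem \ref{deloc} gives $\Pp({\cal B}_0)=0$. So the set $\cal N$ of energies at which $\sup_rX_0(r)<\infty$ is almost surely null. It does not depend on $v_0$, so $\mu({\cal N})=0$ almost surely by the first fact.

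Suppose $H\varphi=E\varphi$ with $\varphi(0)\ne0$. Then $U\psi=\psi$ and $\psi(0)=(i-v_0)\varphi(0)\ne0$. Normalize $\psi(0)=1$ and let $U'=1_{\{0\}^c}U$. By (\ref{Sdef}),
\[
\psi_0(r)=(1-rU')^{-1}(1-U')\psi=\psi-(1-r)(1-rU')^{-1}U'\psi .
\]
This has norm at most $2\|\psi\|$, so $E\in\cal N$. Hence $\mu$ has no atoms, and likewise at every site.

(c) The discrete Peano curve \cite{milne} of order $k$ visits each site of a cube of side $3^k$ once, by nearest neighbor steps. It fills each triadic subcube of side $3^j$ in $3^{dj}$ consecutive steps. Center the cube at the origin and let the curve pass through the origin at time $0$. The central subcube of side $3^j$ is then visited at times $|n|\le3^{dj}$. A subsequential limit as $k\to\infty$ is therefore a bijection $\sigma:\Z\to\Z^d$ with $|\sigma(n)-\sigma(n')|^d\le C|n-n'|$. Relabel the sites of model (b) by $\sigma$.
\end{proof}

Parts (b) and (c) prove the conjecture of Ref.~\cite{js2}. For $d>1$ our hopping is not translation invariant, which the setting of that paper allows. Part (a) lowers the exponent $3/2$ of Ref.~\cite{js1} to $1$, for Cauchy instead of uniform disorder. By part (b), the value $1$ is optimal.

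\section{Conclusions}

For the singular kicked rotor with arbitrarily weak analytic level noise, we have proved the transition predicted in Ref.~\cite{ggw}. The spectrum is pure point for $\alpha>0$ and purely continuous for $\alpha\le0$, at every kick strength. Delocalization rests on analyticity, which prevents interference from cancelling the long jumps, so that resonances occur at every scale. In any dimension this rules out eigenvalues once the kick amplitudes fail to be $p$-summable for some $p>1$. By Theorem \ref{main}(a), no $p<1$ would suffice.

Several predictions of the scaling theory remain unproved. We have not removed the noise, and we have not treated the three dimensional rotor with a smooth potential. We do not determine the level statistics, or whether the continuous spectrum is singular at $\alpha=0$ and absolutely continuous for $\alpha<0$. Our lower bounds on the spreading are also weaker than the predicted growth $|p|\sim t^{1-\alpha}$.

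\end{document}
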